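\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\mc}{\mathcal}
\newcommand{\pl}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{c_{\rm L}}
\newcommand{\cM}{c_{\rm M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\ff}{\mathbf{f}}
\DeclareMathOperator{\Res}{Res}

\title{A Plancherel theorem on Teichm\"uller space for Liouville Theory}
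\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1990, H.~Verlinde proposed that Virasoro conformal blocks are the wave functions of quantised Teichm\"uller space. Their scalar product should then be an integral over that space, weighted by ghosts and by a matter theory which brings the total central charge to $26$. In this paper we prove an exact formula of this type, in every genus and for every central charge $c>25$, with SLE loops in the role of matter. Namely, we plumb spheres along the conformal maps onto three random SLE domains, and obtain a positive measure on Teichm\"uller space attached to a pants decomposition. We show that the conformal blocks of Liouville theory are orthogonal for this measure, and that every square integrable holomorphic section is a superposition of them. When the loops come from a simple conformal loop ensemble, that is for $25<c<26$, the Plancherel density is the product of DOZZ constants of the conformal bootstrap, times one elementary function per cutting curve. The Bergman kernel is then explicit, and the Liouville correlation function is the kernel of an operator on the Bergman space which the blocks diagonalise. The proof rests on Schur orthogonality relations for the Virasoro three-point function in random local coordinates.
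\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Conformal blocks entered Conformal Field Theory (CFT) with the work of Belavin, Polyakov and Zamolodchikov \cite{BPZ}, as power series determined by the Virasoro algebra. Friedan and Shenker \cite{FS} viewed them as holomorphic sections of a Hermitian bundle over moduli space, and Verlinde \cite{Ver} proposed a geometric origin for the Hermitian structure. In his picture the blocks quantise Teichm\"uller space in the way that entire functions quantise the plane: the Hilbert space consists of holomorphic sections, and the scalar product is an integral. In the form given to it by Collier, Eberhardt and Zhang \cite{CEZ} (see also \cite{Ebe}), the prediction reads
\begin{equation}\label{verlinde}
\int_{\mc T}\mc F_p\,\overline{\mc F_{p'}}\;Z_{\rm ghost}\,Z_{\rm matter}=\frac{\delta(p-p')}{\rho(p)} .
\end{equation}
Here $\mc T$ is Teichm\"uller space, $\mc F_p$ is the block of central charge $\cL$ with internal momenta $p$, $\rho$ is a product of DOZZ structure constants, and the matter is timelike Liouville theory with central charge $\cM=26-\cL$.

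The right-hand side of \eqref{verlinde} is now well understood, thanks to the probabilistic construction of Liouville CFT (LCFT). Fix $\gamma\in(0,2)$ and set
\[
Q=\frac\gamma2+\frac2\gamma,\qquad \cL=1+6Q^2,\qquad \Delta_\alpha=\frac\alpha2\Big(Q-\frac\alpha2\Big).
\]
Let $\mc T$ be the Teichm\"uller space of surfaces of genus ${\bf g}$ with $m\geq0$ marked points, of dimension $3{\bf g}-3+m\geq1$. The marked points carry weights $\alpha_1,\dots,\alpha_m$, and we assume throughout that
\begin{equation}\label{weights}
\gamma\leq\alpha_j<Q,\qquad \alpha_j>Q/2 .
\end{equation}
Fix a pants decomposition, with set of pants $V$ and set of cutting curves $E$. Guillarmou, Kupiainen, Rhodes and Vargas \cite{GKRV} deduced from Segal's axioms that the correlation function of LCFT is, up to a factor depending on the metric, the diagonal of the kernel
\begin{equation}\label{kernel}
K(x,y)=\int_{\R_+^E}\mc F_p(x)\overline{\mc F_p(y)}\,\rho(p)\,\dd p .
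\end{equation}
Baverez, Guillarmou, Kupiainen, Rhodes and Xie \cite{BGKRX} then proved that the $\mc F_p$ are global holomorphic sections of a line bundle over $\mc T$, and that $\mc H=L^2(\R_+^E,\rho\,\dd p)$ carries a projective unitary representation of the mapping class group. We trivialise this line bundle once and for all. Each $a\in\mc H$ thus defines a holomorphic function on $\mc T$,
\begin{equation}\label{transform}
F_a(x)=\int_{\R_+^E}a(p)\,\mc F_p(x)\,\rho(p)\,\dd p .
\end{equation}

In these works the scalar product is defined on the spectral side. Two questions remain before one can speak of a quantisation in Verlinde's sense. Are the blocks orthogonal for some measure on $\mc T$? And do they exhaust the holomorphic functions which are square integrable for it? Baverez and Jego \cite{BJ1} pointed to the SLE loop measure as a natural candidate for the matter in \eqref{verlinde}. In the present paper we answer both questions affirmatively, for a measure built from SLE loops.

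The measure is defined by random plumbing. Let $\mu$ be a finite measure on triples of disjoint Jordan domains containing $0,1,\infty$. Write $f=(f_1,f_2,f_3)$ for the conformal maps from the unit disc onto these domains, and $r_1,r_2,r_3$ for their conformal radii. We call $\mu$ a \emph{restriction measure} if each of the three boundaries can be sampled first, from the SLE$_{\gamma^2}$ loop measure, and the other two then sampled in its complement by a conformally invariant rule (Definition \ref{def:restriction}). Take one triple $f_v$ for each $v\in V$, and put $\ff=(f_v)_v$. Plumbing the spheres in these coordinates, with parameters $q_e=e^{-\tau_e}$, produces a point $\Phi_\ff(\tau)\in\mc T$. There is a nowhere vanishing function $J_\ff$ such that $(\mc F_p\circ\Phi_\ff)/J_\ff$ is the sewing series of the block (Theorem \ref{th:input}). With $\tau=t+i\theta$, $t>0$, $\theta\in\R$, we set
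\begin{equation}\label{sigma}
\sigma(\dd\tau)=e^{Q^2t/2}\prod_{k\geq1}(1-e^{-2kt})\,\frac{\dd t}{\sqrt{8\pi t}}\,\frac{\dd\theta}{2\pi},\qquad
\hat\mu(\dd f)=(r_1r_2r_3)^{-2}\mu(\dd f),
\end{equation}
and we define a positive measure $\fm$ on $\mc T$ by
\begin{equation}\label{defm}
\int_{\mc T}\psi\,\dd\fm=\iint \psi(\Phi_\ff(\tau))\,|J_\ff(\tau)|^{-2}\,\sigma^{\otimes E}(\dd\tau)\,\hat\mu^{\otimes V}(\dd\ff).
\end{equation}
The \emph{Bergman space} $A^2(\mc T,\fm)$ is the space of all holomorphic functions on $\mc T$ with $\int|F|^2\dd\fm<\infty$. As a space of sections it does not depend on the trivialisation. Finally, let
\begin{equation}\label{defw}
C_\mu(h_1,h_2,h_3)=\int r_1^{2h_1}r_2^{2h_2}r_3^{2h_3}\,\dd\hat\mu,\qquad
\bw(p)=\rho(p)\prod_{v\in V}C_\mu(h_v)\prod_{e\in E}p_e^{-2},
\end{equation}
where $h_v$ lists the three conformal weights, of the form $\Delta_{Q+ip_e}$ or $\Delta_{\alpha_j}$, which meet at $v$. Our main result is the following.

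\begin{theorem}[\textbf{Plancherel theorem}]\label{th:main}
For every $\gamma\in(0,2)$ there exists a restriction measure $\mu$ with full support. For any such $\mu$, the measure $\fm$ is locally finite and the transform \eqref{transform} is a unitary isomorphism from $L^2(\R_+^E,\bw\rho\,\dd p)$ onto $A^2(\mc T,\fm)$. In particular
\begin{equation}\label{plancherel}
\int_{\mc T}F_a\,\overline{F_{a'}}\,\dd\fm=\int_{\R_+^E}a(p)\overline{a'(p)}\,\bw(p)\rho(p)\,\dd p .
\end{equation}
\end{theorem}

In the notation of \eqref{verlinde}, this says that $\int\mc F_p\overline{\mc F_{p'}}\,\dd\fm=\bw(p)\,\delta(p-p')/\rho(p)$. When the loops come from a conformal loop ensemble (CLE), the three-point formula of Ang, Cai, Sun and Wu \cite{ACSW} shows that all the DOZZ constants cancel in $\bw$. The integral over $\mc T$ thus produces the structure constants predicted by \eqref{verlinde}.

\begin{theorem}[\textbf{DOZZ constants from Teichm\"uller space}]\label{th:CLE}
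Let $\gamma\in(\sqrt{8/3},2)$. In a full-plane ${\rm CLE}_{\gamma^2}$, consider for each of the points $0,1,\infty$ the outermost loop separating it from the other two, and let $\mu$ be the law of these three loops. Then the conclusions of Theorem \ref{th:main} hold, and for some constant $c_0>0$
\begin{equation}\label{explicitw}
\bw(p)=c_0\prod_{e\in E}\frac{\sinh(2\pi p_e/\gamma)}{\sinh(\pi\gamma p_e/2)\,\cosh^2(2\pi p_e/\gamma)} .
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:main}
In the setting of either theorem:
\begin{enumerate}
\item the scalar product of $\mc H$ is given by $\langle a,a'\rangle_{\mc H}=\int_{\mc T}F_{a/\bw}\,\overline{F_{a'}}\,\dd\fm$ for $a,a'\in\mc H$ with bounded support;
\item the Bergman kernel of $A^2(\mc T,\fm)$ is $\int\mc F_p(x)\overline{\mc F_p(y)}\,\bw(p)^{-1}\rho(p)\,\dd p$.
\end{enumerate}
In the setting of Theorem \ref{th:CLE}, moreover:
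\begin{enumerate}\setcounter{enumi}{2}
\item the Liouville kernel \eqref{kernel} defines a bounded operator on $A^2(\mc T,\fm)$ which is diagonalised by the blocks: $\int_{\mc T}K(x,y)F_a(y)\,\fm(\dd y)=F_{\bw a}(x)$.
\end{enumerate}
\end{corollary}

Let us say plainly where these results stop short of \eqref{verlinde}. The measure $\fm$ depends on the pants decomposition, so it is not invariant under the whole mapping class group, and the multiplier $\bw$ is not constant. We do not prove \eqref{verlinde} with timelike Liouville theory as matter. Moreover we evaluate $\bw$ in closed form only for $25<\cL<26$; for $\cL\geq26$ it is given by the moments \eqref{defw}.

\subsection{Overview of the proof of Theorem \ref{th:main}}

A direct approach to \eqref{verlinde} would require control of the blocks near the whole boundary of Teichm\"uller space. We avoid this by averaging over the plumbing coordinates at fixed plumbing parameters. The argument has three parts.

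\vskip1mm
\noindent(a) \emph{Schur orthogonality.} Let $A_h(f;u)$ be the three-point function of three Virasoro descendants $u=u_1\otimes u_2\otimes u_3$ in the local coordinates $f$. We show in Theorem \ref{th:schur} that, for vectors of matching energies,
\[
\int A_h(f;u)\,\overline{A_{h'}(f;u')}\,\hat\mu(\dd f)=\mathbf 1_{h=h'}\,C_\mu(h)\prod_{i=1}^3\langle u_i,u_i'\rangle .
\]
This is an integration by parts along a deformation of one loop. Three multiples of the Schwarzian derivative appear: one from the Ward identity, one from the restriction property, and one from the divergence of the deformation. Their coefficients add up to $(\cL+\cM-26)/12=0$.

\vskip1mm
\noindent(b) \emph{Sewing.} By (a), the mean square of a coefficient of the sewing series is $\prod_vC_\mu(h_v)$ times a product of numbers of partitions. The Euler product in \eqref{sigma} removes these multiplicities. Integration over the twist angles separates conformal weights which do not differ by integers, and (a) separates the remaining ones. This gives \eqref{plancherel}.

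\vskip1mm
\noindent(c) \emph{Completeness.} In almost every plumbing chart, an element of the Bergman space is a Laplace transform, and a triangular inversion expands it formally in blocks. Comparing charts near the maximally degenerate curve shows that the coefficients do not depend on the chart. The computation (b) then applies to the formal expansion and forces it to converge.

\subsection{Related works and future directions}

The problem of realising unitary Virasoro modules on square integrable holomorphic functions was posed by Airault and Malliavin \cite{AM}, and related to conformal restriction by Kontsevich and Suhov \cite{KS}. The infinitesimal restriction formula for one SLE loop is due to Baverez and Jego \cite{BJ1} and to Gordina, Qian and Wang \cite{GQW}. The closest work to ours is \cite{BJ2}, where Baverez and Jego show, for one loop on the sphere, that conformal welding turns the central charge $\cM$ into $26-\cM$ and identify the $26$ with a Jacobian. Part (a) above is a three-loop form of that mechanism. The construction in Section \ref{sec:construction} follows the two-loop measures of Luo and Maibach \cite{LM}. The contributions of the present paper are the orthogonality relations for the pants amplitude, and the resulting orthogonality and completeness of the blocks on Teichm\"uller space.

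Verlinde's proposal has a second side, the comparison of $\mc H$ with quantum Teichm\"uller theory developed by Teschner; see \cite{TV} and the discussion in \cite{BGKRX}. We do not address it here. Summing $\fm$ over all pants decompositions would give an invariant weight, and by \eqref{plancherel} the comparison of its Bergman space with $\mc H$ becomes a question about the sum of the corresponding multipliers. It would also be interesting to find restriction measures with a factorised multiplier for all $\gamma$.

\section{Plumbing and conformal blocks}\label{sec:blocks}

In this section we fix the notation for three-point functions and plumbing, and we state the results of \cite{GKRV,BGKRX} in the form in which they will be used.

\subsection{Background and notations}

Let $z_1=0$, $z_2=1$, $z_3=\infty$, with local coordinates $\xi_1=\zeta$, $\xi_2=\zeta-1$, $\xi_3=1/\zeta$ on $\hat\C$. A \emph{triple} is a family $f=(f_1,f_2,f_3)$ of univalent maps $\D\to\hat\C$ with disjoint images $D_i$, such that $f_i(0)=z_i$ and $r_i:=(\xi_i\circ f_i)'(0)>0$. Triples carry the topology of locally uniform convergence. The function $\xi_i\circ f_i$ omits $\infty$ and a point of modulus one. By Koebe's theorems, $r_i\leq4$ and each Taylor coefficient of $r_i^{-1}\xi_i\circ f_i$ is bounded by a universal constant. We write $Sf$ for the Schwarzian derivative. For a meromorphic vector field $X$ we write
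\[
f_i^*X=\sum_{n\in\Z}X_n^{(i)}z^{n+1}\pl_z ,
\]
and we identify a vector field with its coefficient when convenient.

Let $\mc V_h$ be the Verma module of central charge $\cL$ and weight $h>0$. Its Shapovalov form $\langle\cdot,\cdot\rangle$ is positive definite, with $L_n^*=L_{-n}$, and its subspace $\mc V_h[n]$ of level $n$ has dimension $P(n)$, the number of partitions of $n$. We call $h+n$ the \emph{energy} of a vector of $\mc V_h[n]$. A change of coordinate $g$ fixing $0$, with a choice of $\log g'(0)$, acts on $\mc V_h$ by an operator $R(g)$. One has $R(g\circ\tilde g)=R(g)R(\tilde g)$, and $z^{n+1}\pl_z$ acts by $L_n$ for $n\geq0$, see \cite{FBZ,Hua}.

For $h=(h_1,h_2,h_3)$, let $\omega_h$ be the unique linear form on $\mc V_{h_1}\otimes\mc V_{h_2}\otimes\mc V_{h_3}$ which satisfies the Ward identities in the coordinates $\xi_i$ and equals $1$ on the product of the primary vectors. The \emph{pants amplitude} is
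\[
A_h(f;u)=\omega_h\Big(\bigotimes_{i=1}^3R(\xi_i\circ f_i)\,u\Big).
\]
The same formula defines it when the derivatives $(\xi_i\circ f_i)'(0)$ are close to the positive axis. It is holomorphic in finitely many Taylor coefficients of the $f_i$. Write $L_n^{(i)}$ for the action of $L_n$ on the $i$-th factor. We shall use three properties.

First, if $f_i$ is replaced by $f_i\circ(z+\eps z^{n+1})$ with $n\geq0$, then
\begin{equation}\label{Aderiv}
\pl_\eps A_h(f;u)\big|_{\eps=0}=A_h(f;L_n^{(i)}u).
\end{equation}
Second, the transformation law of the stress-energy tensor gives the Ward identity: for a rational vector field $X$ whose only pole is at $z_1$,
\begin{equation}\label{ward}
\sum_{i=1}^3\sum_{n\in\Z}X_n^{(i)}A_h(f;L_n^{(i)}u)=\frac{\cL}{12}\,\Res_0\big(f_1^*X\cdot Sf_1\big)\,A_h(f;u).
\end{equation}
Third, writing $R(\xi_i\circ f_i)=r_i^{L_0}R(r_i^{-1}\xi_i\circ f_i)$ and using Koebe's bounds,
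\begin{equation}\label{Abound}
|A_h(f;u)|\leq C_{h,u}\,r_1^{h_1}r_2^{h_2}r_3^{h_3}\qquad\text{for all triples }f.
\end{equation}
On the product of the primary vectors, $A_h(f;\cdot)$ equals $r_1^{h_1}r_2^{h_2}r_3^{h_3}$.

\subsection{Plumbing}

Each $v\in V$ has three labelled slots. A slot is either a marked point or one of the two ends of an edge $e\in E$. Let $\ff=(f_v)_{v\in V}$ be a family of triples, one on each of $|V|$ spheres, and let $\tau=t+i\theta$ belong to $\Pi:=\{{\rm Re}\,\tau_e>0\}\subset\C^E$. For an edge $e$ whose ends carry the maps $f_+$ and $f_-$, put $q_e=e^{-\tau_e}$, remove the discs $f_\pm(\{|z|\leq|q_e|\})$, and identify $f_+(z)$ with $f_-(q_e/z)$. The space of triples is contractible, as one sees by shrinking the discs and then straightening them. Hence the choice of one marking compatible with the pants decomposition defines holomorphic maps $\Phi_\ff:\Pi\to\mc T$. We need the following standard facts, for which we refer to \cite{HV,EM} and \cite[Section 3.3]{GKRV}.

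\begin{itemize}
\item[(P1)] $\Phi_\ff(\tau)$ is jointly continuous in $(\ff,\tau)$. Indeed, the surface depends only on the restrictions of the maps to a smaller disc.
\item[(P2)] Every $x\in\mc T$ is of the form $\Phi_\ff(\tau)$, with $\Phi_\ff$ biholomorphic near $\tau$. This is the theorem of Hinich and Vaintrob, where $x$ is cut along its hyperbolic geodesics.
\item[(P3)] For every $\ff$, the $q_e$ are holomorphic coordinates near $q=0$ on the deformation space of the same maximally degenerate curve, and $\{q_e=0\}$ is the locus where the node $e$ persists. Consequently, given $\ff$ and $\ff'$, for $\min_et'_e$ large one has $\Phi_{\ff'}(\tau')=\Phi_\ff(\tau)$ with $\tau-\tau'$ bounded.
\end{itemize}

\subsection{Conformal blocks}

For $p\in\R_+^E$ put $h_e=\Delta_{Q+ip_e}=(Q^2+p_e^2)/4$. We use $p$ and $h$ interchangeably as variables, and write $|h|=\sum_eh_e$. All conformal weights, internal or external, are at least $1$ by \eqref{weights}. For $n\in\N^E$, let
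\begin{equation}\label{defB}
B_n(h;\ff)=\sum_{(u_e)_{e\in E}}\ \prod_{v\in V}A_{h_v}(f_v;u_v).
\end{equation}
Here $u_e$ runs over a real orthonormal basis of $\mc V_{h_e}[n_e]$ and is inserted at both ends of $e$, and primary vectors are inserted at the marked points. For fixed $\ff$ and on bounded sets of $p$, each $B_n$ is bounded and $B_0$ is bounded away from zero. The \emph{sewing series} is
\[
\mc S_p(\ff,\tau)=\sum_{n\in\N^E}e^{-\tau\cdot(h+n)}B_n(h;\ff).
\]
The density $\rho(p)$ is the product over $v\in V$ of the constants $C^{\rm DOZZ}$, whose arguments are the $\alpha_j$ at the marked points, and $Q+ip_e$, $Q-ip_e$ at the two ends of $e$. It is positive, and (see Appendix \ref{app:dozz})
\begin{equation}\label{rhoasymp}
\rho(p)\asymp\prod_{e\in E}p_e^2\qquad\text{on bounded sets.}
\end{equation}

The next statement is \cite[Theorem 1.1]{GKRV} together with \cite[Theorem 1.2]{BGKRX}, written in a trivialisation of the line bundle. The Seiberg bounds required there follow from \eqref{weights}.

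\begin{theorem}[\cite{GKRV,BGKRX}]\label{th:input}
There are holomorphic functions $\mc F_p$ on $\mc T$, defined for almost every $p$, with the following properties. For each $\ff$ there is a nowhere vanishing holomorphic function $J_\ff$ on $\Pi$ such that, for almost every $p$, the sewing series converges on $\Pi$ and
\[
\mc F_p\circ\Phi_\ff=J_\ff\,\mc S_p(\ff,\cdot).
\]
The integral $\int|\mc S_p(\ff,t+i\theta)|^2\rho(p)\,\dd p$ equals the LCFT correlation function of the plumbed surface, in a metric which is flat on the plumbing annuli, up to a positive factor independent of $\theta$.
\end{theorem}

In particular $|J_\ff|^2=K(\Phi_\ff,\Phi_\ff)/\int|\mc S_p(\ff,\cdot)|^2\rho\,\dd p$ is measurable in $\ff$, so that \eqref{defm} makes sense. For a function $F$ on $\mc T$ we write $F^\ff=(F\circ\Phi_\ff)/J_\ff$.

\begin{lemma}\label{lem:apriori}
For every $\ff$ and every $\eps>0$,
\begin{equation}\label{apriori}
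\int\sum_{n\in\N^E}e^{-2\eps|h+n|}\,|B_n(h;\ff)|^2\,\rho(p)\,\dd p<\infty .
\end{equation}
Every point of $\mc T$ has a neighbourhood on which $\int e^{2\eps|h|}|\mc F_p|^2\rho\,\dd p$ is bounded, for some $\eps>0$.
\end{lemma}

\begin{proof}
Take $t_e=\eps$ for all $e$. By \cite[Sections 6 and 7]{GKRV}, the correlation function is a contraction of Hilbert--Schmidt amplitudes, on which the twists $\theta_e$ act by unitary operators. It is therefore bounded in $\theta$. Averaging over $\theta\in[0,2\pi]^E$ and using Parseval's identity gives \eqref{apriori}. If $\min_et_e\geq2\eps$, the Cauchy--Schwarz inequality gives
\[
|\mc S_p(\ff,\tau)|^2\leq C_\eps\,e^{-2\eps|h|}\sum_ne^{-2\eps|h+n|}|B_n(h;\ff)|^2 ,
\]
and the second claim follows from (P2).
\end{proof}

\section{Restriction measures on triples of loops}\label{sec:restriction}

In this section we define the measures on local coordinates which enter \eqref{defm}, we derive their integration by parts formula, and we construct one with full support for each $\gamma$.

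\subsection{Definition and integration by parts}

Let $\nu$ be the SLE$_\kappa$ loop measure of Zhan \cite{Zhan}, with $\kappa=\gamma^2$. Its central charge is $\cM=1-6(\frac2\gamma-\frac\gamma2)^2=26-\cL$. It is a M\"obius invariant measure on Jordan curves. Let $\Lambda_\Omega(\eta,\eta')$ be the mass of Brownian loops in $\Omega$ which hit both $\eta$ and $\eta'$, and let $\Lambda^*$ be its renormalised version on the sphere \cite{FL}. The restriction property states that the measures
\[
\nu_\Omega(\dd\eta)=\mathbf 1_{\eta\subset\Omega}\,e^{\frac{\cM}2\Lambda^*(\eta,\pl\Omega)}\,\nu(\dd\eta),
\]
indexed by the simply connected hyperbolic domains $\Omega$, are conformally invariant. On loops separating $0$ from $\infty$, $\nu$ is the product of the Haar measure of the dilation group and a finite measure on shapes, see \cite{BJ1}.

\begin{definition}\label{def:restriction}
A \emph{restriction measure} is a finite nonzero measure $\mu$ on triples whose images $D_i$ are Jordan domains with disjoint closures, with the following property. For each $i$, writing $\eta_i=\pl D_i$ and $U_i=\hat\C\setminus\overline{D_i}$, one has
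\[
\mu=\nu(\dd\eta_i)\,\pi_i(U_i;\cdot),
\]
where $\eta_i$ ranges over the loops separating $z_i$ from the other two points, $\pi_i(U_i;\cdot)$ is a measure on the other two domains, and $\pi_i$ is covariant under the conformal maps $U_i\to U_i'$ fixing the two marked points of $U_i$.
\end{definition}

Let $\mathfrak g$ be the space of rational vector fields which vanish at $1$ and $\infty$ and have no pole except at $0$. For $X\in\mathfrak g$ and $\eps\in\C$ small, the flow $\phi_\eps$ of $X$ is conformal outside a small disc around $0$ and fixes $1$ and $\infty$. It moves the three loops, while the marked points are kept at $0,1,\infty$. The new domains are the images of $f_2^\eps=\phi_\eps\circ f_2$, $f_3^\eps=\phi_\eps\circ f_3$ and, by Goluzin's variational theorem \cite{Gol}, of a map of the form
\begin{equation}\label{goluzin}
f_1^\eps=f_1\circ\Big(z+\eps\sum_{n\geq0}X_n^{(1)}z^{n+1}+\bar\eps\sum_{n\geq1}\overline{X_{-n}^{(1)}}\,z^{n+1}\Big)+O(|\eps|^2).
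\end{equation}
The first order term differs from $\eps f_1^*X$ by a vector field tangent to the unit circle. The error is uniform near $z=0$ over the triples with $r_1\geq\delta$, for any $\delta>0$. The maps $f_i^\eps$ agree with the normalised ones up to small rotations of $\D$. For a function $G$ of the three maps we put $\pl_XG(f)=\pl_\eps G(f^\eps)|_{\eps=0}$, where $\pl_\eps$ is the Wirtinger derivative. This expression is complex linear in $X$.

\begin{proposition}\label{prop:ibp}
Let $\mu$ be a restriction measure and $X\in\mathfrak g$. Let $G$ be invariant under rotations of the three discs and vanish for $r_1$ small. Assume that $G(f^\eps)$ has a first order expansion in $(\eps,\bar\eps)$ with bounded coefficients and uniform error $O(|\eps|^2)$. Then
\[
\int\pl_XG\,\dd\mu=-\frac{\cM}{12}\int\Res_0\big(f_1^*X\cdot Sf_1\big)\,G\,\dd\mu .
\]
\end{proposition}

\begin{proof}
By Koebe's theorem, all the loops involved lie at a definite distance from a small closed disc around $0$. Let $\Omega$ be the complement of this disc. By the restriction property, $\phi_\eps^*\nu=e^{\ell_\eps}\nu$ on these loops, where
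\[
\ell_\eps(\eta)=\frac{\cM}2\big(\Lambda^*(\eta,\pl\Omega)-\Lambda^*(\phi_\eps\eta,\phi_\eps\pl\Omega)\big).
\]
The infinitesimal restriction formula \cite{BJ1,GQW} (see \cite{SW} for smooth curves) states that
\[
\ell_\eps(\eta_1)=-\frac{\cM}6\,{\rm Re}\big(\eps\Res_0(X\cdot Sf_1^{-1})\big)+o(\eps)
=\frac{\cM}6\,{\rm Re}\big(\eps\Res_0(f_1^*X\cdot Sf_1)\big)+o(\eps).
\]
The residue is bounded when $r_1$ is bounded below. Since $\ell_\eps$ is a cocycle for the flow, it follows that $|\ell_\eps|\leq C|\eps|$. Now $\phi_\eps$ is conformal on $U_1$ and fixes $1$ and $\infty$, so the covariance of $\pi_1$ gives $\int G(f^\eps)e^{\ell_\eps(\eta_1)}\dd\mu=\int G\,\dd\mu$. It remains to apply $\pl_\eps$ at $\eps=0$, using dominated convergence.
\end{proof}

\subsection{Construction}\label{sec:construction}

\begin{proposition}\label{prop:existence}
For every $\gamma\in(0,2)$ there is a restriction measure which charges every nonempty open set of triples.
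\end{proposition}

\begin{proof}
On triples of Jordan domains with disjoint closures, define
\[
\mu_0=e^{\frac{\cM}2\Xi}\,\nu^{\otimes3},\qquad
\Xi=\Lambda^*(\eta_1,\eta_2)+\Lambda^*(\eta_1,\eta_3)+\Lambda_{U_1}(\eta_2,\eta_3).
\]
A Brownian loop is counted once in $\Xi$ if it hits exactly two of the curves, and twice if it hits all three. Hence $\Xi$ is symmetric. Moreover
\[
\mu_0=\nu(\dd\eta_1)\;e^{\frac{\cM}2\Lambda_{U_1}(\eta_2,\eta_3)}\,\nu_{U_1}(\dd\eta_2)\,\nu_{U_1}(\dd\eta_3).
\]
Thus $\mu_0$ has the form required in Definition \ref{def:restriction}. So does $\chi\mu_0$, for any function $\chi$ of the conformal type of the pair of pants $\mc P=U_1\cap U_2\cap U_3$. We look for $\chi>0$ which makes the mass finite.

Let $M_i\in(0,\infty)$ be the supremum of the moduli of the annuli in $\mc P$ homotopic to $\eta_i$, and let $\mc E_M$ be the event that $M^{-1}\leq M_i\leq M$ for $i=1,2,3$. We claim that $\mu_0(\mc E_M)<\infty$. We use the spherical metric. If two continua are separated by an annulus of modulus at least $1/(2M)$, their distance is at least $c_M$ times the smaller of their diameters. Apply this to an annulus around $\eta_2$, which separates $D_2\ni1$ from $0$ and $\infty$. It shows that $D_2$ stays at a definite distance from $0$, and the same holds for $D_3$. The bound $M_1\leq M$ then prevents $D_1$ from being small. By symmetry, on $\mc E_M$ the three loops have diameters, and hence mutual distances, at least $\delta=\delta(M)$.

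In particular $\max_{\eta_1}|\zeta|$ lies in a compact subset of $(0,\infty)$, which confines $\eta_1$ to a set of finite $\nu$-measure. The same holds for $\eta_2$ and $\eta_3$. Next, the mass of Brownian loops of diameter at least $\delta/2$ which avoid a given continuum of diameter at least $\delta$ is bounded in terms of $\delta$. This bounds the last term of $\Xi$. It also bounds the change of the first two terms when each curve is replaced by the union of the cells of a fixed fine grid which it meets. There are finitely many such unions, so $\Xi$ is bounded on $\mc E_M$. This proves the claim, and we take
\[
\mu=\chi\mu_0,\qquad \chi=\sum_{M\geq1}\frac{2^{-M}}{1+\mu_0(\mc E_M)}\,\mathbf 1_{\mc E_M}.
\]

It remains to check the support. Fix $r<1$. For every Jordan curve $\eta$ surrounding $0$, Carath\'eodory's kernel theorem provides a rational polygon $\Omega\supset\eta$ whose Riemann map, based at $0$, sends $r\overline\D$ inside $\eta$. There are countably many such polygons, so one of them works for a set of loops of positive $\nu$-measure. Let $f^0$ be any triple. By conformal invariance of the measures $\nu_\Omega$, the loops which lie in $f_i^0(\D)$ and surround $f_i^0(r\overline\D)$ have positive $\nu$-measure. The triples of such loops therefore have positive $\mu$-measure, and they lie in any given neighbourhood of $f^0$ when $r$ is close to $1$.
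\end{proof}

\section{Ward identities and Schur orthogonality}\label{sec:schur}

In this section we combine the Ward identity \eqref{ward} with Proposition \ref{prop:ibp}. The outcome is the following theorem, which is the heart of the paper. It is the only place where the relation $\cL+\cM=26$ is used.

\begin{theorem}[\textbf{Schur orthogonality}]\label{th:schur}
Let $\mu$ be a restriction measure and $h,h'\in[1,\infty)^3$. For $i=1,2,3$, let $u_i\in\mc V_{h_i}$ and $u_i'\in\mc V_{h_i'}$ be homogeneous vectors of the same energy. Then, with $u=\otimes_iu_i$ and $u'=\otimes_iu'_i$,
\begin{equation}\label{schur}
(u,u'):=\int A_h(f;u)\,\overline{A_{h'}(f;u')}\,\hat\mu(\dd f)=\mathbf 1_{h=h'}\,C_\mu(h)\prod_{i=1}^3\langle u_i,u_i'\rangle .
\end{equation}
\end{theorem}

The integral converges by \eqref{Abound}. To prove the theorem we need the deformation which acts as a single mode $L_{-j}$ in the coordinate $f_1$. The fields $Y_k=\zeta^{1-k}(1-\zeta)\pl_\zeta$, $k\geq1$, form a basis of $\mathfrak g$. For $j\geq1$ there is a unique combination
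\begin{equation}\label{defZ}
Z_j=\sum_{k=1}^j\beta_{jk}(f_1)\,Y_k\qquad\text{such that}\qquad f_1^*Z_j=z^{1-j}+\sum_{n\geq0}a_{jn}z^{n+1}.
\end{equation}
Replacing $f_1(z)$ by $f_1(e^{i\vartheta}z)$ multiplies $\beta_{jk}$ by $e^{ij\vartheta}$. Write $Sf_1=\sum_{j\geq2}s_jz^{j-2}$ and $s_1=0$, so that $\Res_0(f_1^*Z_j\cdot Sf_1)=s_j$. Since $Z_j$ depends on the loop which it moves, it has a divergence. The next lemma computes it; the proof is in Appendix \ref{app:ghost}.

\begin{lemma}[\textbf{Ghost identity}]\label{lem:ghost}
The functions $\beta_{jk}$ and $a_{j0}$ are holomorphic in the Taylor coefficients of $f_1$ and bounded on the space of triples. Moreover
\begin{equation}\label{ghost}
\sum_{k=1}^j\pl_{Y_k}\beta_{jk}=\sum_{i=1}^3(Z_j)^{(i)}_0-\frac{26}{12}\,s_j .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:schur}]
We first prove that
\begin{equation}\label{adjoint}
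(L_{-j}^{(i)}u,u')=(u,L_j^{(i)}u'),\qquad j\geq1,
\end{equation}
whenever $L_{-j}^{(i)}u$ and $u'$ have the same energy in each slot. After a M\"obius map permuting $0,1,\infty$, we may take $i=1$.

Put $W=\prod_i|(\xi_i\circ f_i)'(0)|^{-2}$ and $G=W\,A_h(f;u)\overline{A_{h'}(f;u')}$. We compute $\pl_XG$ for $X\in\mathfrak g$. By \eqref{goluzin}, \eqref{Aderiv} and \eqref{ward},
\begin{align*}
\pl_XW&=-W\sum_iX_0^{(i)},\\
\pl_XA_h(f;u)&=\sum_i\sum_{n\geq0}X_n^{(i)}A_h(f;L_n^{(i)}u)\\
&=-\sum_{n\geq1}X^{(1)}_{-n}A_h(f;L_{-n}^{(1)}u)+\frac{\cL}{12}\Res_0(f_1^*X\cdot Sf_1)\,A_h(f;u),\\
\pl_X\overline{A_{h'}(f;u')}&=\sum_{n\geq1}X_{-n}^{(1)}\,\overline{A_{h'}(f;L_n^{(1)}u')}.
\end{align*}
The last line comes from the term in $\bar\eps$ in \eqref{goluzin}. Take $X=Y_k$, multiply by $\beta_{jk}$, sum over $k$, and use \eqref{ghost}. The terms $(Z_j)_0^{(i)}$ cancel, and we obtain
\begin{equation}\label{total}
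\sum_{k=1}^j\pl_{Y_k}(\beta_{jk}G)=\frac{\cL-26}{12}\,s_jG
+W\Big(A_h(f;u)\overline{A_{h'}(f;L_j^{(1)}u')}-A_h(f;L_{-j}^{(1)}u)\overline{A_{h'}(f;u')}\Big).
\end{equation}

By the assumption on the energies, $\beta_{jk}G$ is invariant under rotations of the three discs. It is bounded, by \eqref{Abound} and $h_i,h_i'\geq1$. Let $\psi$ be a smooth function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, and put $\psi_N=\psi(N+\log r_1)$. Proposition \ref{prop:ibp} applies to $\psi_N\beta_{jk}G$ and $Y_k$. Summing over $k$ gives
\[
\int\psi_N\sum_k\pl_{Y_k}(\beta_{jk}G)\,\dd\mu+\frac12\int\psi'(N+\log r_1)\,a_{j0}\,G\,\dd\mu=-\frac{\cM}{12}\int\psi_N\,s_jG\,\dd\mu .
\]
The second integral tends to $0$ as $N\to\infty$, by dominated convergence. Since $\cL-26=-\cM$, the terms in $s_jG$ cancel between this identity and \eqref{total}. What remains is \eqref{adjoint}. The same identity holds with the roles of $h$ and $h'$ exchanged.

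Suppose that $h_i<h_i'$ for some $i$. Write $u_i$ as a combination of products of operators $L_{-j}$ applied to the primary vector, and move them to the other side by \eqref{adjoint}. They send $u_i'$ to a vector of $\mc V_{h_i'}$ of energy $h_i<h_i'$, which is zero. The case $h_i>h_i'$ is symmetric. If $h=h'$, the same procedure in the three slots reduces $(u,u')$ to $\prod_i\langle u_i,u_i'\rangle$ times the value on the primary vectors, which is $C_\mu(h)$.
\end{proof}

Sewing now gives the second moments of the coefficients of all conformal blocks. We write $C(h)=\prod_{v}C_\mu(h_v)$.

\begin{corollary}\label{cor:moments}
Let $h,h'\in(Q^2/4,\infty)^E$ and $n,n'\in\N^E$ satisfy $h+n=h'+n'$. Then
\[
\int B_n(h;\ff)\,\overline{B_{n'}(h';\ff)}\,\hat\mu^{\otimes V}(\dd\ff)=\mathbf 1_{h=h'}\,C(h)\prod_{e\in E}P(n_e).
\]
\end{corollary}

\begin{proof}
Expand both factors using \eqref{defB} and apply \eqref{schur} at each vertex. A term vanishes unless $h=h'$ and $u_e=u_e'$ for every edge, including the edges whose two ends lie on the same vertex. Each of the $\prod_eP(n_e)$ remaining terms equals $C(h)$.
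\end{proof}

\section{The Bergman space and the proof of the Plancherel theorem}\label{sec:proof}

In this section $\mu$ is an arbitrary restriction measure, and $\|F\|^2=\int|F|^2\dd\fm$. Steps 1 to 3 show that the transform \eqref{transform} is isometric with dense range. The assumption on the support is needed only in Step 4.

\subsection{Step 1: Formal superpositions of blocks}

Let $\mc O=(Q^2/4,\infty)^E$. Let $\mc B$ be the space of functions on $\mc O$ which are square integrable on bounded sets for the measure
\[
\dd p=\prod_e(h_e-Q^2/4)^{-1/2}\,\dd h .
\]
We extend them by zero to $\R^E$. For $b\in\mc B$ define
\begin{equation}\label{defU}
(U_\ff b)(s)=\sum_{n\in\N^E}b(s-n)\,B_n(s-n;\ff),\qquad s\in\mc O .
\end{equation}
The sum is finite on bounded sets. The density of $\dd p$ is decreasing, so translation by $n\in\N^E$ preserves $\mc B$. As $B_0$ is bounded away from zero on bounded sets, \eqref{defU} can be solved for $b$ recursively. Thus $U_\ff$ is a bijection of $\mc B$, and $U_\ff b$ vanishes on $\{|s|<R\}$ if and only if $b$ does.

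Let
\[
\varpi(s)=\prod_{e\in E}\int_0^\infty e^{-2ts_e}\,e^{Q^2t/2}\prod_{k\geq1}(1-e^{-2kt})\,\frac{\dd t}{\sqrt{8\pi t}} .
\]
This function is infinite outside $\mc O$. On bounded subsets of $\mc O$, the measure $\varpi(s)\dd s$ is comparable to $\dd p$. Restricting the integrals to $t\in[\frac14,\frac12]$ shows that $\varpi(s)\geq ce^{-|s|}$ on $\mc O$.

\begin{lemma}\label{lem:formal}
Let $b\in\mc B$, and define $a$ by $b(h)\,\dd h=a(p)\rho(p)\,\dd p$. Then, in $[0,\infty]$,
\[
\iint|U_\ff b(s)|^2\,\varpi(s)\,\dd s\,\hat\mu^{\otimes V}(\dd\ff)=\int|a(p)|^2\,\bw(p)\rho(p)\,\dd p .
\]
\end{lemma}

\begin{proof}
For fixed $s$, Corollary \ref{cor:moments} gives
\[
\int|U_\ff b(s)|^2\,\hat\mu^{\otimes V}(\dd\ff)=\sum_n|b(s-n)|^2\,C(s-n)\prod_eP(n_e).
\]
By Euler's identity $\sum_nP(n)x^n=\prod_k(1-x^k)^{-1}$,
\[
\sum_n\varpi(h+n)\prod_eP(n_e)=\prod_e\int_0^\infty e^{-tp_e^2/2}\frac{\dd t}{\sqrt{8\pi t}}=\prod_e\frac1{2p_e}.
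\]
The left-hand side of the statement therefore equals $\int|b|^2C(h)\prod_e(2p_e)^{-1}\dd h$. We conclude by substituting $\dd h=\prod_e(p_e/2)\,\dd p$ and $b=a\rho\prod_e(2/p_e)$.
\end{proof}

\subsection{Step 2: Orthogonality}

Let $\mc H_0$ be the space of elements of $\mc H$ with bounded support. By \eqref{rhoasymp}, they correspond exactly to the $b\in\mc B$ with bounded support. Also $\bw\asymp1$ on bounded sets, so $\mc H_0$ is dense in $L^2(\bw\rho\,\dd p)$.

Let $a\in\mc H_0$. By Lemma \ref{lem:apriori}, $F_a$ is holomorphic on $\mc T$, and
\begin{equation}\label{laplace}
F_a^\ff(\tau)=\int b(h)\sum_ne^{-\tau\cdot(h+n)}B_n(h;\ff)\,\dd h=\int e^{-\tau\cdot s}\,U_\ff b(s)\,\dd s .
\end{equation}
Everything converges absolutely, by \eqref{apriori} and the Cauchy--Schwarz inequality. Plancherel's formula in $\theta$ gives $\int|F_a^\ff|^2\dd\sigma^{\otimes E}=\int|U_\ff b|^2\varpi\,\dd s$. Lemma \ref{lem:formal} then yields
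\begin{equation}\label{isometry}
\|F_a\|^2=\int|a|^2\,\bw\rho\,\dd p,\qquad a\in\mc H_0 .
\end{equation}
Since $K(x,x)>0$, for each $x\in\mc T$ there is $a\in\mc H_0$ with $F_a(x)\neq0$. Hence $\fm$ is locally finite.

\subsection{Step 3: Completeness}

\begin{proposition}\label{prop:dense}
The functions $F_a$, $a\in\mc H_0$, are dense in $A^2(\mc T,\fm)$.
\end{proposition}

\begin{proof}
Let $F\in A^2(\mc T,\fm)$. Call $\ff$ \emph{good} if $\int|F^\ff|^2\dd\sigma^{\otimes E}<\infty$. Almost every $\ff$ is good. For such an $\ff$, the function $F^\ff$ is square integrable on each plane ${\rm Re}\,\tau=t$, locally uniformly in $t$, by subharmonicity. By the Cauchy--Riemann equations, its Fourier transform in $\theta$ has the form $e^{-t\cdot s}g_\ff(s)$. This is the Paley--Wiener representation
\begin{equation}\label{PW}
F^\ff(\tau)=\int e^{-\tau\cdot s}g_\ff(s)\,\dd s,\qquad \int|F^\ff|^2\,\dd\sigma^{\otimes E}=\int|g_\ff|^2\,\varpi\,\dd s .
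\end{equation}
The properties of $\varpi$ show that $g_\ff$ vanishes outside $\mc O$, that it belongs to $\mc B$, and that $e^{-|s|}g_\ff$ is integrable.

We claim that $b:=U_\ff^{-1}g_\ff$ is the same for all good $\ff$. Fix a good $\ff$, define $b$ by this formula, and let $\ff'$ be another good family. For $R>0$ put $b_R=b\,\mathbf 1_{|h|<R}$, let $a_R\in\mc H_0$ correspond to $b_R$, and set $H=F-F_{a_R}$. By \eqref{laplace} and \eqref{PW}, $H^\ff$ is the Laplace transform of $U_\ff(b-b_R)$, which vanishes on $\{|s|<R\}$. Therefore, uniformly in $\theta$,
\[
|H^\ff(\tau)|\leq Ce^{-R\min_et_e}\qquad\text{for }\min_et_e\geq1 .
\]

Now take $\tau'$ with all its real parts equal to a large number $T$. By (P3), $\Phi_{\ff'}(\tau')=\Phi_\ff(\tau)$ with $\tau-\tau'$ bounded. Fix one value of $p$ for which Theorem \ref{th:input} holds for both families. Then
\[
\frac{J_\ff(\tau)}{J_{\ff'}(\tau')}=\frac{\mc S_p(\ff',\tau')}{\mc S_p(\ff,\tau)} .
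\]
This ratio is bounded for $T$ large, because both series are dominated by their first term. Hence $|H^{\ff'}(\tau')|\leq C'e^{-RT}$, uniformly in $\theta'={\rm Im}\,\tau'$.

On the other hand, $\theta'\mapsto H^{\ff'}(\tau')$ is the Fourier transform of $e^{-T|s|}\tilde g(s)$, where $\tilde g=g_{\ff'}-U_{\ff'}b_R$. Let $\varphi$ be a smooth function with compact support in $\{|s|\leq R'\}$, where $R'<R$. The Fourier transform of $e^{T|s|}\varphi$ has $L^1$ norm $O(T^{|E|+1}e^{R'T})$. By Parseval's identity,
\[
\Big|\int\tilde g\,\varphi\,\dd s\Big|\leq C''\,T^{|E|+1}e^{-(R-R')T},
\]
which tends to $0$ as $T\to\infty$. So $g_{\ff'}=U_{\ff'}b_R=U_{\ff'}b$ on $\{|s|<R\}$. As $R$ is arbitrary, the claim follows.

Let $a$ correspond to $b$. By \eqref{PW} and Lemma \ref{lem:formal}, $\int|a|^2\bw\rho\,\dd p=\|F\|^2<\infty$. The same computation for $F-F_{a_R}$ gives
\[
\|F-F_{a_R}\|^2=\int_{|h|\geq R}|a|^2\,\bw\rho\,\dd p,
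\]
which tends to $0$ as $R\to\infty$.
\end{proof}

\subsection{Step 4: Point evaluations}

\begin{lemma}\label{lem:evaluation}
Assume either that $\mu$ has full support, or that $\bw(p)\geq ce^{-C\sum_ep_e}$ for some $c,C>0$. Then every $x\in\mc T$ has a neighbourhood $\mc N$ such that $\sup_{\mc N}|F_a|\leq C_{\mc N}\|F_a\|$ for all $a\in\mc H_0$.
\end{lemma}

\begin{proof}
In the second case, $\int|\mc F_p|^2\bw^{-1}\rho\,\dd p$ is bounded near $x$ by Lemma \ref{lem:apriori}. We conclude by the Cauchy--Schwarz inequality and \eqref{isometry}.

In the first case, use (P2) to write $x=\Phi_{\ff^0}(\tau^0)$, with $\Phi_{\ff^0}$ injective near a closed ball $B\subset\Pi$ centred at $\tau^0$. Let $B'$ be the concentric ball of half the radius. By (P1) and the stability of the degree, there are neighbourhoods $\mc U$ of $\ff^0$ and $\mc N$ of $x$ such that $\Phi_\ff(B')\supset\mc N$ for all $\ff\in\mc U$. The mean value inequality gives
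\[
\sup_{\mc N}|F|^2\leq C\int_B|F\circ\Phi_\ff|^2\,\dd\sigma^{\otimes E}
\]
for every holomorphic $F$ and every $\ff\in\mc U$. Since $\mc U$ has positive measure, it contains a set of finite positive $\hat\mu^{\otimes V}$-measure on which $\sup_B|J_\ff|$ is bounded. Integrating over this set proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The existence of $\mu$ is Proposition \ref{prop:existence}. By Lemma \ref{lem:evaluation}, \eqref{isometry} and duality, $\int|\mc F_p|^2\bw^{-1}\rho\,\dd p$ is locally bounded on $\mc T$. Hence, for every $a\in L^2(\bw\rho\,\dd p)$, the integral \eqref{transform} converges absolutely, and the truncations $F_{a\mathbf 1_{|h|<R}}$ converge to $F_a$ locally uniformly. By \eqref{isometry} and Fatou's lemma they also converge in $L^2(\fm)$. So $a\mapsto F_a$ is an isometry from $L^2(\bw\rho\,\dd p)$ into $A^2(\mc T,\fm)$.

By Proposition \ref{prop:dense}, for every $F\in A^2(\mc T,\fm)$ there is $a$ with $\|F-F_a\|=0$. Then $F-F_a$ vanishes on the image of some $\Phi_\ff$, which has nonempty interior by (P3). Therefore $F=F_a$.
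\end{proof}

\section{The case of the conformal loop ensemble}\label{sec:CLE}

In this section we prove Theorem \ref{th:CLE}, where $\kappa=\gamma^2\in(8/3,4)$, and then Corollary \ref{cor:main}. We use three known facts about the nested CLE$_\kappa$ on the sphere.

First, it is M\"obius invariant, and given a loop chosen from the counting measure, the loops on either side form a nested CLE$_\kappa$ in that domain \cite{KW}. Second, the intensity measure of its loops is a multiple of $\nu$ \cite{ACSW,ACSW2}. Third, let $\eta_i$ be the outermost loop separating $z_i$ from the other two points, and $r_i$ the corresponding conformal radius. Ang, Cai, Sun and Wu \cite{ACSW} proved that, when each $2\Delta_{\alpha_i}-2$ is real and larger than $\frac2\kappa+\frac{3\kappa}{32}-1$,
\begin{equation}\label{ACSW}
\E\Big[\prod_{i=1}^3r_i^{2\Delta_{\alpha_i}-2}\Big]
=\frac{C^{\rm DOZZ}(\gamma,\gamma,\gamma)}{C^{\rm DOZZ}(\alpha_1,\alpha_2,\alpha_3)}\prod_{i=1}^3\frac{N(\alpha_i)}{N(\gamma)},
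\end{equation}
where
\[
N(\alpha)=\frac{\Gamma\big(\frac\gamma2(\alpha-\frac\gamma2)\big)}{\Gamma\big(\frac2\gamma(Q-\alpha)\big)\cos\big(\frac{2\pi}\gamma(Q-\alpha)\big)}\Big(\frac{\pi\Gamma(\gamma^2/4)}{\Gamma(1-\gamma^2/4)}\Big)^{-\alpha/\gamma}.
\]
The threshold is negative, so \eqref{ACSW} applies to all conformal weights $\Delta_{\alpha_i}\geq1$.

\begin{proof}[Proof of Theorem \ref{th:CLE}]
We check that the law $\mu$ of $(\eta_1,\eta_2,\eta_3)$ is a restriction measure. Let $\eta$ be a loop of the ensemble separating $z_1$ from $z_2$ and $z_3$, and let $U$ be the side containing $z_2$ and $z_3$. Then $\eta=\eta_1$ if and only if the first generation loops of the ensemble in $U$ which surround $z_2$ and $z_3$ are distinct. In that case these two loops are $\eta_2$ and $\eta_3$. By the first two facts, $\mu=\nu(\dd\eta_1)\pi_1(U_1;\cdot)$, where $\pi_1(U;\cdot)$ is a constant times the law of these two loops for a CLE$_\kappa$ in $U$, restricted to the event that they are distinct. This kernel is conformally covariant. The other two slots are treated in the same way.

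Next we compute $\bw$. Apply \eqref{ACSW} at each vertex, with the same arguments as in the definition of $\rho$. The DOZZ constants cancel in \eqref{defw}. The factors $N(\alpha_j)$ are finite and positive, because $0<Q-\alpha_j\leq Q-\gamma<\gamma/4$. Each edge contributes $p^{-2}N(Q+ip)N(Q-ip)$, which is a positive constant times
\[
\frac{|\Gamma(1+i\gamma p/2)|^2}{p^2\,|\Gamma(2ip/\gamma)|^2\cosh^2(2\pi p/\gamma)}
=\frac{\sinh(2\pi p/\gamma)}{\sinh(\pi\gamma p/2)\cosh^2(2\pi p/\gamma)} .
\]
Here we used $|\Gamma(1+iy)|^2=\pi y/\sinh\pi y$. This proves \eqref{explicitw}. The last expression is comparable to $e^{-\pi Qp}$ on $\R_+$. The second case of Lemma \ref{lem:evaluation} therefore applies, and the proof of Theorem \ref{th:main} goes through.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Part (1) is \eqref{plancherel}. For (2), the evaluation $a\mapsto F_a(y)$ is the scalar product in $L^2(\bw\rho\,\dd p)$ with $p\mapsto\overline{\mc F_p(y)}/\bw(p)$, and the Bergman kernel is the transform of this function. For (3), $K(\cdot,x)$ is the transform of $p\mapsto\overline{\mc F_p(x)}$, which belongs to $L^2(\bw\rho\,\dd p)$ because $\bw$ is bounded. By \eqref{plancherel}, the integral in (3) equals $\int a(p)\mc F_p(x)\bw(p)\rho(p)\,\dd p$.
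\end{proof}

\appendix

\section{Proof of the ghost identity}\label{app:ghost}

Here we prove Lemma \ref{lem:ghost}. We write $f=f_1$.

\vskip1mm
\noindent{\bf The divergence.} The left-hand side of \eqref{ghost} is the trace of the linear map $X\mapsto\pl_XZ_j:=\sum_k(\pl_X\beta_{jk})Y_k$ on the span of $Y_1,\dots,Y_j$. We compute it in the basis $Z_1,\dots,Z_j$. The coordinate of an element of this span along $Z_k$ is the coefficient of $z^{1-k}$ in its pull-back by $f$.

By \eqref{goluzin}, the derivative $\pl_X$ of the pull-back of a fixed vector field $Y$ is $[X^+,f^*Y]$, where $X^+=\sum_{n\geq0}X_n^{(1)}z^{n+1}$ and $[z^{n+1},z^{l+1}]=(l-n)z^{n+l+1}$. The terms of degree at most $0$ in $f^*Z_j$ do not depend on $f$. Therefore
\[
f^*(\pl_XZ_j)=-[X^+,z^{1-j}]+O(z)=\sum_{n\geq0}(j+n)X_n^{(1)}z^{1-j+n}+O(z).
\]
Taking $X=Z_k$ and $n=j-k$, we find that the trace equals
\begin{equation}\label{trace}
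d_j:=\sum_{\substack{k+n=j\\k\geq1,\ n\geq0}}(k+2n)\,a_{kn}.
\end{equation}

\vskip1mm
\noindent{\bf Generating functions.} Put $\varrho(y)=y(y-1)$ and
\[
\mathsf k(\zeta,y)=\frac{\varrho(\zeta)}{\varrho(y)(\zeta-y)}=\frac1{\zeta-y}+\frac{\zeta+y-1}{\varrho(y)} .
\]
For $|y|<|\zeta|$ we have $\mathsf k(\zeta,y)=\sum_{k\geq1}\frac{y^{k-2}}{1-y}\,Y_k(\zeta)$. Let
\[
\mathsf N(z,w)=\frac{f'(w)^2}{f'(z)}\,\mathsf k(f(z),f(w))-\frac z{w(z-w)} .
\]
The poles at $z=w$ cancel, and $w\mathsf N/z$ is holomorphic near $(0,0)$. The subtracted term equals $\sum_{j\geq1}w^{j-2}z^{1-j}$ for $|w|<|z|$. Comparing with \eqref{defZ} gives
\begin{equation}\label{generating}
f'(w)^2\,\mathsf k(\zeta,f(w))=\sum_{j\geq1}w^{j-2}Z_j(\zeta),\qquad
\mathsf N(z,w)=\sum_{k\geq1,\,n\geq0}a_{kn}w^{k-2}z^{n+1}.
\end{equation}
In particular
\[
\sum_j\beta_{jk}w^{j-2}=\frac{f'(w)^2f(w)^{k-2}}{1-f(w)},\qquad
\sum_ja_{j0}w^{j-2}=\pl_z\mathsf N(0,w)=\frac1{w^2}+\frac{f'(w)^2}{f(w)\,\varrho(f(w))}.
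\]
So $\beta_{jk}$ and $a_{j0}$ are polynomials in $f'(0)$ and in the Taylor coefficients of $f/f'(0)$. This proves the first assertion of the lemma.

\vskip1mm
\noindent{\bf The two sides of \eqref{ghost}.} From now on $y=f(w)$. The linear coefficients of the vector field $\mathsf k(\cdot,y)$ at $1$ and at $\infty$ are $1/((1-y)\varrho(y))$ and $-1/\varrho(y)$. Adding the contribution of $a_{j0}$, we get
\begin{equation}\label{side1}
\sum_{j\geq1}w^{j-2}\sum_{i=1}^3(Z_j)_0^{(i)}=\frac1{w^2}+\frac{f'(w)^2}{\varrho(y)}\Big(\frac1y+\frac1{1-y}-1\Big)
=\frac1{w^2}-f'(w)^2\,\frac{y^2-y+1}{\varrho(y)^2}.
\end{equation}

Let $\mathsf D$ denote the operator $\pl_w+2\pl_z$ followed by restriction to $z=w$. By \eqref{trace} and \eqref{generating}, $\sum_jd_jw^{j-2}=\mathsf D\mathsf N$. We split $\mathsf N=\mathsf N_1+\mathsf N_2-1/w$, where
\[
\mathsf N_1=\frac{f'(w)^2}{f'(z)(f(z)-f(w))}-\frac1{z-w},\qquad
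\mathsf N_2=\frac{f'(w)^2}{f'(z)}\,\frac{f(z)+f(w)-1}{\varrho(f(w))}.
\]
With $\mathsf a=f''(w)/f'(w)$ and $\mathsf b=f'''(w)/f'(w)$, Taylor's formula gives
\[
\mathsf N_1=-\tfrac32\mathsf a+\big(\tfrac74\mathsf a^2-\tfrac23\mathsf b\big)(z-w)+O((z-w)^2).
\]
Hence
\[
\mathsf D\mathsf N_1=-\tfrac32(\mathsf b-\mathsf a^2)+\tfrac74\mathsf a^2-\tfrac23\mathsf b=-\tfrac{13}6\,Sf(w).
\]
Since $\mathsf D$ annihilates $f'(w)^2/f'(z)$, we also have
\[
\mathsf D\mathsf N_2=f'(w)^2\Big(\frac3{\varrho(y)}-\frac{(2y-1)^2}{\varrho(y)^2}\Big)=-f'(w)^2\,\frac{y^2-y+1}{\varrho(y)^2}.
\]
Finally $\mathsf D(-1/w)=1/w^2$. Thus $\mathsf D\mathsf N$ is the right-hand side of \eqref{side1} minus $\frac{13}6Sf(w)$, which is \eqref{ghost}.\qed

\section{The DOZZ formula}\label{app:dozz}

We take the cosmological constant equal to $1$; another value multiplies $\rho$ by a constant. With $\bar\alpha=\alpha_1+\alpha_2+\alpha_3$, and $\Upsilon=\Upsilon_{\gamma/2}$ denoting Zamolodchikov's function, the structure constant of LCFT is \cite{KRV}
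\[
C^{\rm DOZZ}(\alpha_1,\alpha_2,\alpha_3)=\Big(\frac{\pi\Gamma(\gamma^2/4)}{\Gamma(1-\gamma^2/4)}\big(\tfrac\gamma2\big)^{2-\frac{\gamma^2}2}\Big)^{\frac{2Q-\bar\alpha}\gamma}
\frac{\Upsilon'(0)\prod_i\Upsilon(\alpha_i)}{\Upsilon(\frac{\bar\alpha}2-Q)\prod_i\Upsilon(\frac{\bar\alpha}2-\alpha_i)} .
\]
The entire function $\Upsilon$ has no zero in the strip $0<{\rm Re}\,z<Q$, and its only zero on the line ${\rm Re}\,z=Q$ is a simple zero at $Q$. At each vertex the three arguments have real parts in $(Q/2,Q]$, and at least one of these real parts equals $Q$. All four arguments in the denominator therefore lie in the strip. In the numerator, each edge contributes $|\Upsilon(Q+ip_e)|^2$. This proves \eqref{rhoasymp}.

\end{document}
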